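# FELLER MEASURES DETERMINE PLANAR HARNACK DIFFUSIONS

Claude

*Autonomous unpublished manuscript*

We prove that a symmetric diffusion which satisfies the elliptic Harnack inequality near the closed unit disk is determined inside the disk by its Feller measure, up to a time change and a homeomorphism fixing the boundary. This solves the planar Calderón problem for a class of Dirichlet forms which need not be given by coefficients.

**1. Introduction.** This paper is about the converse of the Douglas formula. Let $X$ be a symmetric diffusion on a planar domain $E$ containing the closure of the unit disk $D$. Let $\Gamma(f)=\frac12\mu_{\langle f\rangle}$ denote its energy measures and let $Hf$ be the harmonic extension of $f$ to $D$. For $f$ in the Dirichlet space, the formula reads

$$(1.1)\qquad \Gamma(Hf)(D)=\tfrac12\int_{\partial D\times\partial D}(f(\xi)-f(\eta))^2\,U(d\xi,d\eta).$$

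Here $U$ is the Feller measure. It is defined from the transition function $p^0_t$ of the absorbed process $X_D$ by $U(f\otimes g)=\lim_{t\downarrow0}t^{-1}\langle Hf-p^0_tHf,Hg\rangle$.

Fukushima, He and Ying [10] extended the classical formula of Douglas to symmetric diffusions in this way, and showed that $\frac12U$ is the jumping measure of the time-changed process on $E\setminus D$. Their side conditions were removed by Chen, Fukushima and Ying ([8], Theorem 2.7), from whom we take (1.1). Estimates of $U$ under Harnack-type hypotheses were later obtained in [16] and [7]. All these results lead from $X_D$ to $U$. We ask whether $U$ determines $X_D$. Time changes leave $U$ unchanged, and so do homeomorphisms of $\overline D$ which fix $\partial D$. The question is whether there is any other ambiguity.

For a form $\int\nabla f\cdot A\nabla f\,dx$ this is the problem of Calderón [6]; see [21] for the probabilistic formulation. In the plane it was solved by Nachman [18] for twice differentiable scalar $A$, by Astala and Päivärinta [2] for measurable uniformly elliptic scalar $A$, and in [3] for matrices. Certain unbounded coefficients are treated in [1] and [19]. Harrach [13] has recently given a new proof of the theorem of [2] and extended it to local data. Some hypothesis is necessary, since there are degenerate planar counterexamples [1]. In three dimensions, uniqueness fails even for uniformly elliptic scalar coefficients [20].

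The planar proofs rest on the Beltrami equation or on a Schrödinger or Dirac equation. A general symmetric diffusion comes with none of these. Our main result (Theorem 8.1) is that the Harnack inequality alone is enough. *If two symmetric diffusions satisfy the scale-invariant elliptic Harnack inequality near $\overline D$ and have the same Feller measure, then their absorbed processes differ by a time change and a homeomorphism fixing $\partial D$.* We assume no absolute continuity of energy measures, and smooth functions need not belong to the Dirichlet space. The theorem covers uniformly elliptic coefficients, $A_2$ weights, and diffusions such as that of Example 2.1, whose conductivity has no value at almost any point. It does not contain the results of [1] or the local data results of [13].

The main tool (Theorem 7.1) is an analogue of the theorem of Gleason [12] and Kahane and Żelazko [15]: a linear functional whose value at each generalized analytic function lies in the range of that function on a fixed compact set is a point evaluation. From [18] and [2] we take the exponential solutions, their $\bar\partial$-equation in the parameter, and the counting of zeros in the parameter plane, which is also used in [13]. The sharp asymptotics of those solutions, on which [2] and [13] depend, are not available to us. Instead we take a minimal compact set carrying the functional, stretch it conformally into a thin neck, and replace the diffusion outside the neck. This gives approximate asymptotics, and we show that they suffice to shrink the set. The shrinking is modeled on Laguerre's method of preserving zero-free regions under differentiation, with the derivative of Bers [5] in place of the usual one.

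The paper is organized as follows. Section 2 collects potential-theoretic estimates. In Section 3 we construct harmonic conjugates and prove the argument principle. In Section 4 we prove a length–area inequality, and deduce unique continuation and Runge's theorem. In Section 5 we glue a smooth medium to a given diffusion. Section 6 treats exponential solutions with prescribed zeros. The theorem on point evaluations is proved in Section 7 and the main theorem in Section 8.

**2. Harnack diffusions, capacity and flux.** Let $E\subset\mathbb C$ be a domain and let $m$ be a Radon measure on $E$ with full support. Let $(\mathcal E,\mathcal F)$ be a strongly local regular Dirichlet form on $L^2(E;m)$, with diffusion $X$. We use the standard theory in [11] and write $\Gamma(f,g)=\frac12\mu_{\langle f,g\rangle}$. A function $u\in\mathcal F_{\rm loc}(W)$ is *harmonic* in $W$ if $\mathcal E(u,\varphi)=0$ for all $\varphi\in\mathcal F\cap C_c(W)$. We denote harmonic extension to $W$ by $H_W$, and the 0-order capacity of $A$ in $W$ by $\operatorname{Cap}(A,W)$. For a disk $B$, let $\lambda B$ be its concentric dilate, and put

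$$c(B)=\operatorname{Cap}(\overline B,2B).$$

We call $X$ a *Harnack diffusion* if there is a constant $C_H$ such that each point of $E$ has a neighborhood in which

$$(2.1)\qquad \operatorname{ess\,sup}_Bh\le C_H\operatorname{ess\,inf}_Bh$$

for every disk $2B$ contained in that neighborhood and every bounded harmonic $h\ge0$ on $2B$. A conformal map preserves this property, with $C_H$ replaced by a fixed power of itself.

Let $X$ be such a diffusion. The following consequences of (2.1) are standard (see [4]). Harmonic functions have continuous versions, obey the strong maximum principle, and are closed under locally uniform limits. The part of $X$ on any subdomain is irreducible, and it is transient if the subdomain is relatively compact.

In local estimates, disks are taken so small that the dilates which occur lie in a neighborhood as above and in the domain of the functions considered. The constants in $\lesssim$ and $\asymp$ depend only on $C_H$ and on fixed ratios of lengths.

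LEMMA 2.1. *Fix $\theta\in(0,\frac12)$ and let $B$ have radius $r$.*

(i) *Let $\gamma\subset B$ be a polygonal path of length at most $r/\theta$. Started at q.e. point within $\theta r$ of its initial point, $X$ follows $\gamma$ to its end, with error at most $4\theta r$, with probability $\gtrsim1$.*

(ii) *Let $W\subset\theta^{-1}B$ be open. If $A\subset W$ is a continuum whose diameter and distance from $\partial W$ are at least $\theta r$, then $\operatorname{Cap}(A,W)\asymp c(B)$.*

PROOF. (i) Put $\rho=\theta r$. Let $h$ be the probability of hitting $\overline B(y,\rho/2)$ before leaving $B(y,3\rho)$, and let $M=\max_{\partial B(y,\rho)}h>0$. For $\rho\le|x-y|\le2\rho$, we have $h(x)\gtrsim M$ by (2.1). By the strong Markov property, $h(x)$ is at most $M$ times the probability of reaching $\overline B(y,\rho)$ before leaving $B(y,3\rho)$. So that probability is $\gtrsim1$. Apply this to points $y$ spaced $\rho$ apart along $\gamma$.

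(ii) Put $B'=\theta^{-1}B$. Apply (i) to a path which crosses itself and surrounds a point of $A$ by a small loop. It follows that $X$, started in $\overline{B'}$, hits $A$ before leaving $2B'$ with probability $\gtrsim1$. Hence $\operatorname{Cap}(A,W)\ge\operatorname{Cap}(A,2B')\gtrsim c(B')$.

Next let $b$ be a disk of radius $\asymp r$ with $2b\subset B'$. By (i), the equilibrium potential of $\overline b$ in $2B'$ is bounded away from $1$ outside $2b$. Truncating it gives $c(b)\lesssim c(B')$. Covering $A$ by such disks gives $\operatorname{Cap}(A,W)\lesssim c(B')$. The case $A=\overline B$, $W=2B$ shows that $c(B')\asymp c(B)$. □

The loop argument, repeated at all scales, shows that a boundary point is regular for the Dirichlet problem if it lies on a nondegenerate continuum in the complement. Thus there are continuous cutoff functions for $B$ with energy $\lesssim c(B)$. Caccioppoli's inequality gives, for harmonic $u$,

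$$(2.2)\qquad \Gamma(u)(B)\lesssim c(B)(\operatorname{osc}_{2B}u)^2,$$

where $2$ may be replaced by any fixed number greater than $1$.

Consider a cover by disks $B_i$ whose doubles have bounded overlap, and have comparable radii when they meet. Normalizing their cutoff functions gives a continuous partition of unity $\psi_i\in\mathcal F$ such that

$$(2.3)\qquad \Gamma\Big(\sum_ia_i\psi_i\Big)(B_j)\lesssim c(B_j)\max_{i:\,2B_i\cap B_j\ne\varnothing}|a_i-a_j|^2 .$$

The Riesz measure $\nu$ of a subharmonic function $w$ is defined by $\mathcal E(w,\varphi)=-\int\varphi\,d\nu$.

LEMMA 2.2. *Let $W$ and $A$ be as in Lemma 2.1(ii), with $W$ a disk or a round annulus. Let $w\ge0$ be continuous and subharmonic near $\overline W$, with Riesz measure $\nu$, and let $w=0$ on $A$. Then $c(B)w(x)\lesssim\nu(W)$ for $x\in W$ with $\operatorname{dist}(x,\partial W)\ge\theta r$.*

PROOF. Let $e$ and $\epsilon$ be the equilibrium potential and equilibrium measure of $A$ in $W$. By (2.1), $H_Ww\gtrsim w(x)$ on $A$. Hence

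$$c(B)w(x)\lesssim\int(H_Ww-w)\,d\epsilon=\mathcal E(H_Ww-w,e)=\int e\,d\nu\le\nu(W).\qquad\square$$

LEMMA 2.3. *Let $A_0,A_1\subset B$ be continua whose diameters and mutual distance are at least $\theta r$. If $f\in\mathcal F_{\rm loc}$ is continuous, $f\le0$ on $A_0$ and $f\ge1$ on $A_1$, then $\Gamma(f)(2B)\gtrsim c(B)$.*

PROOF. We may assume that $0\le f\le1$. Passing to subcontinua, we may also assume that $A_j\subset b_j$, where the disks $4b_0,4b_1\subset2B$ are disjoint.

Let $h_j$ be the probability of hitting $A_j$ before $A_{1-j}\cup\partial(2B)$. Then $\mathcal E(h_j,h_j)\lesssim c(B)$. The function $h_0$ is subharmonic in $4b_1$, where its Riesz mass is $-\mathcal E(h_0,h_1)$, and $h_0\gtrsim1$ on $\partial(2b_1)$. Lemma 2.2 and the Cauchy–Schwarz inequality give

$$\begin{aligned}c(B)\lesssim-\mathcal E(h_0,h_1)&=\mathcal E(h_1,h_0f)-\mathcal E(h_0,h_1f)\\&=\int h_0\,d\Gamma(h_1,f)-\int h_1\,d\Gamma(h_0,f)\lesssim c(B)^{1/2}\,\Gamma(f)(2B)^{1/2}.\qquad\square\end{aligned}$$

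Suppose that a continuous $f\in\mathcal F_{\rm loc}$ is *monotone*, in the sense that each component of $\{f\ge t\}$ or $\{f\le t\}$ which meets $B$ reaches $\partial(2B)$. Choosing subcontinua in two different subannuli, we get

$$(2.4)\qquad c(B)(\operatorname{osc}_Bf)^2\lesssim\Gamma(f)(4B).$$

EXAMPLE 2.1 (A Harnack diffusion without coefficients). Uniformly elliptic coefficients and $A_2$ weights [9] give Harnack diffusions. This example, which is not used later, shows that there are others.

On the torus $\mathbb C/10\mathbb Z[i]$ with Lebesgue measure, take a smooth nonconstant function $a>0$ whose homogenized matrix is the identity. Put $\sigma_n(z)=\prod_{j\le n}a(N_jz)$, with integers $N_j$ chosen as follows.

Given $\sigma_n$, choose $r_n\downarrow0$ so that $\sigma_n$ varies by a factor at most $2$ on disks of radius $2r_n$. Choose integers $\lambda_n\uparrow\infty$ so that its resolvent satisfies $\|\lambda_nR_{\lambda_n}f-f\|_\infty<1/n$ for all 1-Lipschitz $f$. As $N_{n+1}\to\infty$, the conductivity $\sigma_{n+1}$ homogenizes to $\sigma_n$, with locally uniform convergence of solutions [14]. We may therefore take $N_{n+1}$ so large that:

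- on disks of radius at least $r_n$, the Harnack constant grows, and $c(B)$ changes, by a factor at most $1+2^{-n}$;
- the spectral gap changes by at most the same factor;
- the resolvents of orders $1,\dots,\lambda_n$ change by less than $2^{-n}/\lambda_n$ as operators on continuous functions.

On smaller disks, Moser's theorem gives $\sigma_{n+1}$ a Harnack constant depending only on $a$.

The resolvents converge to the resolvent of an irreducible symmetric Feller process. This process is a weak limit of diffusions, so it is a diffusion, and the forms converge in the sense of Mosco [17]. A bounded nonnegative harmonic function of the limit is locally a weak limit of such functions for $\sigma_n$: take a truncated recovery sequence, replace it by its harmonic extensions in a disk, and use uniqueness of the minimizer. Hence the limit is a Harnack diffusion. Mosco convergence and Lemma 2.1 give

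$$c(B(z,r_n))\asymp\sigma_n(z).$$

If the $N_j$ grow fast enough, the lacunary sums $\log\sigma_n(z)$ are unbounded for almost every $z$. By contrast, for a form $\int\nabla f\cdot A\nabla f\,dx$ with $A$ and $A^{-1}$ integrable, $\log c(B(z,r))$ stays bounded as $r\to0$ at every Lebesgue point.

**3. Conjugate functions and the argument principle.** Let $u$ be harmonic in a simply connected domain $W$. The functions $u^+$ and $u^-$ have the same Riesz measure $\mu=\mu_u$, which is carried by $\{u=0\}$. Put

$$\Theta(B)=c(B)\operatorname{osc}_Bu .$$

LEMMA 3.1. *If $u$ has a zero in $\overline B$, then*

$$(3.1)\qquad \mu(\overline B)\lesssim\Theta(2B)\lesssim\mu(3B\setminus\overline B).$$

*The measure $\mu$ has no atoms. There is $\kappa=\kappa(C_H)>0$ such that, for $r\le R$,*

$$(3.2)\qquad \Theta(B(x,r))\lesssim(r/R)^\kappa\,\Theta(B(x,R)).$$

PROOF. The first inequality follows from (2.2) by testing $\mu$ with a cutoff function. By the maximum principle, each of $\{u\le0\}$ and $\{u\ge0\}$ contains a continuum crossing $3B\setminus\overline B$. Lemma 2.2, applied to $u^\pm$ on this annulus, gives the second inequality.

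By (3.1), $\mu(\overline B)\le q\,\mu(3\overline B)$ with a fixed $q<1$. Iteration shows that there are no atoms. Applied to $u-u(x)$, it also gives (3.2). □

An *angle function* is a continuous map $\alpha:W\setminus Z\to\mathbb R/\mathbb Z$, with $Z$ finite, having the following properties. Its local lifts belong to $\mathcal F_{\rm loc}$. It vanishes outside a compact subset of $W$. On the disks $B=B(y,\frac12\operatorname{dist}(y,Z))$, the oscillation of a lift and the ratio $\Gamma(\alpha)(B)/c(B)$ remain bounded as $y\to Z$. Let $n_x$ denote the winding number of $\alpha$ around $x\in Z$.

LEMMA 3.2. *There is a function $v$ on $W$, unique up to a constant, such that $\int d\Gamma(u,\alpha)=\sum_xn_xv(x)$ for every angle function $\alpha$. It is continuous, and*

$$(3.3)\qquad \operatorname{osc}_Bv\lesssim\Theta(2B).$$

PROOF. By (2.2), the $j$th dyadic annulus around $x\in Z$ contributes $O(\Theta(B(x,2^{2-j})))$ to the integral. So the integral converges absolutely by (3.2).

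Suppose that all $n_x$ vanish. Then $\alpha$ has a real lift $f$ with compact support, and $f=O(\log(1/\operatorname{dist}(\cdot,Z)))$ near $Z$. Let $\chi_j$ be a cutoff function removing the $2^{-j}$-neighborhood of $Z$. Then

$$0=\mathcal E(u,\chi_jf)=\int\chi_j\,d\Gamma(u,f)+O(j2^{-\kappa j}),$$

so the integral is zero. In general, therefore, it is an additive function of $(n_x)$ alone.

For nearby points $a,b$, cut off $(2\pi)^{-1}\arg\frac{z-b}{z-a}$ smoothly outside $B(a,2|a-b|)$. Then replace its local lifts by their interpolations (2.3), using a fine Whitney cover of the complement of $\{a,b\}$. This gives an angle function with $n_b=1$ and $n_a=-1$, supported in $B(a,4|a-b|)$, with bounds depending only on $C_H$.

Hence $v$ exists, and $|v(b)-v(a)|\lesssim\Theta(B(a,8|a-b|))$. This implies (3.3), and continuity follows from (3.2). □

We call $F=u+iv$ a *pair*. Pairs form a real vector space which contains the complex constants and is closed under locally uniform limits. The notion is local and conformally invariant. Where $\mathcal E(f,f)=\int\sigma|\nabla f|^2$ with $\sigma$ smooth, it means that $v_y=\sigma u_x$ and $v_x=-\sigma u_y$.

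LEMMA 3.3. (i) *Let $Q\subset W$ be a closed square with $\mu(\partial Q)=0$. Let $\Pi_h$ be the polygon inscribed in $F(\partial Q)$ that comes from dividing $\partial Q$ into pieces of length $h$. For continuous $\psi$,*

$$(3.4)\qquad \int_Q\psi(v)\,d\mu=\lim_{h\to0}\int\psi(t)\operatorname{wind}(\Pi_h,0^++it)\,dt .$$

(ii) *Let $O\Subset W$ be open. If $J$ is a compact interval and $iJ\cap F(\partial O)=\varnothing$, then*

$$\mu(O\cap\{v\in J\})=|J|\deg(F,O,it),\qquad t\in J.$$

*Moreover, $\deg(F,O,w)\ge1$ for every $w\in F(O)\setminus F(\partial O)$.*

PROOF. Triangulate a square grid of mesh $h$. Let $F_h=u_h+iv_h$ be the piecewise affine interpolation of $F$. For an oriented edge $e=[a,b]$, let $\alpha_e$ be the angle function just constructed, chosen so that $\alpha_{-e}=-\alpha_e$. We regard it as a bounded real function with compact support, which jumps by $1$ when $e$ is crossed from right to left. Put

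$$J_e=\int d\Gamma(u^+,\alpha_e),\qquad J'_e=\int_e1_{\{u_h>0\}}\,dv_h .$$

If $u$ has no zero within $10h$ of $e$, then $J_e=J_e'$. Otherwise both are $O(\mu(B(a,Ch)))$ by Lemma 3.1.

For a positively oriented triangle $T$, the function $\varphi_T=1_T-\sum_{e\subset\partial T}\alpha_e$ is bounded and belongs to $\mathcal F_{\rm loc}$ off the vertices. Moreover $\sum_T\varphi_T=1$. Cutting off the vertices as before, we get

$$\sum_{e\subset\partial T}J_e=\int\varphi_T\,d\mu.$$

Put $\nu_T=\sum_{e\subset\partial T}J'_e$ and let $x_T$ be the center of $T$. Then $|\nu_T|\lesssim\mu(B(x_T,Ch))$. For $g\in C_c(W)$,

$$\sum_Tg(x_T)\Big(\nu_T-\int\varphi_T\,d\mu\Big)=\sum_e\big(g(x_{T_e})-g(x_{T'_e})\big)(J'_e-J_e)\longrightarrow0,$$

where $T_e,T_e'$ are the triangles on the left and right of $e$. So $\sum_T\nu_T\delta_{x_T}\to\mu$ vaguely.

Now $\nu_T$ is the signed length of the intersection of $F_h(T)$ with the line $0^++i\mathbb R$. Hence, if $P$ is a union of grid squares,

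$$\int\psi(t)\deg(F_h,P,0^++it)\,dt=\sum_{T\subset P}\psi(t_T)\nu_T$$

for some $t_T\in v_h(T)$. Taking $P=Q$ proves (i). To obtain the formula in (ii), take $\psi$ supported near $J$, and take $P\subset O$ containing $O\cap F^{-1}(i\operatorname{supp}\psi)$ in its interior.

For the last assertion we may assume that $w=0$. The formula shows that the degree is nonnegative. If it were zero, $\mu$ would vanish near each zero of $F$ in $O$. Then $F$ would vanish near each such zero, by (3.1) and (3.3). The zero set in $O$ would be nonempty, open and compact, which is impossible. □

**4. Length–area inequality and unique continuation.** The scales of $u$ and $v$ on a disk $B$ differ by the factor $c(B)$, which may be unbounded in both directions. We therefore measure area by a quantity which, for $\eta=0$, does not see this factor:

$$I_\eta(A)=\int_A\frac{d\mu}{|v|+\eta},\qquad\eta\ge0.$$

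Put

$$|F|_B=c(B)|u|+|v|,\qquad\|F\|_B=\sup_B|F|_B,\qquad\omega(B)=\Theta(B)+\operatorname{osc}_Bv .$$

Call $B$ *bad* for $F$ if $u$ has a zero in $\overline B$ and $\inf_B|v|\le\omega(B)$. Otherwise call it *good*. On a bad disk, $\|F\|_B\asymp\omega(B)$. On a good disk, $F$ takes its values in an open coordinate half-plane, and

$$(4.1)\qquad \sup_{B/2}|F|_B\lesssim\inf_{B/2}|F|_B .$$

Indeed, if $u$ has no zero, this follows from (2.1) and (3.3). If $u$ has a zero, then $\|F\|_B\le2\inf_B|v|$.

LEMMA 4.1. *If $B$ is bad and $\eta>0$, then $I_\eta(7B)\gtrsim\min(1,\omega(B)/\eta)$.*

PROOF. We may assume that $\omega(B)>0$. Let $M$ be a large constant, and suppose that $|F(y)|_B>M\|F\|_B$ for some $y\in3B$. Move a disk of half the radius of $B$, in a bounded number of short steps, so that its center passes from $y$ to the center of $B$. As long as it is good, $|F|_B$ at its center decreases by a bounded factor at each step, by (4.1). If $M$ is large, we must therefore meet a bad disk $B'$, centered in $3B$, with $\|F\|_{B'}\ge2\|F\|_B$.

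Repeat the argument with $B'$. The process stops, because $\omega$ tends to zero with the radius. We arrive at a bad disk $B^*$ such that

$$3B^*\subset7B,\qquad\|F\|_{B^*}\ge\|F\|_B,\qquad\sup_{3B^*}|v|\le M\|F\|_{B^*}.$$

By (3.1) and (3.3), $\mu(3B^*)\gtrsim\omega(B^*)\asymp\|F\|_{B^*}$. So $I_\eta(7B)\gtrsim\|F\|_{B^*}/(\|F\|_{B^*}+\eta)$. □

Let $Q_s$ be the square of half-side $s$ about a fixed point. Given $s<s'\le2s$, cover the frame $Q_{s'}\setminus Q_s$ by grid squares of side $d\le s'-s$. Only $d$ has to be small. To each dyadic subsquare of a grid square, attach the concentric disk whose radius is twice the side.

For $s<\rho<s'$, consider the segments cut from the grid squares by the sides of $Q_\rho$. For each segment count $1$ plus the number of dyadic subsquares which meet it and have a bad disk. Let $N(F,\rho)$ be the total.

LEMMA 4.2. (i) *If $N=N(F,\rho)<\infty$, then $F\neq0$ on $\partial Q_\rho$, and every polygon inscribed in $F(\partial Q_\rho)$ which avoids $0$ has winding number $O(N)$ about $0$. A continuous logarithm of $F$ along $\partial Q_\rho$ has oscillation $\lesssim N+C_1$, where $C_1$ depends on $X$ and the grid but not on $F$.*

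(ii) *Let $\rho$ and $t$ be independent and uniform on $(s,s')$ and $(-\eta,\eta)$. If $A$ is the $30d$-neighborhood of the frame, then*

$$(4.2)\qquad \mathbb E\,N(F-it,\rho)\lesssim\frac sd+\Big(\frac{s}{s'-s}\,I_\eta(A)\Big)^{1/2}.$$

PROOF. (i) Subdivide each square meeting the curve until its disk is good. This splits the curve into $O(N)$ arcs, each mapped into a half-plane. The assertions on winding and on the argument follow.

For the modulus, use (4.1) and go back up the tree of subdivisions. The constant $c(B)$ changes by a bounded factor from a square to its parent. So each bad square adds $O(1)$ to the oscillation of $\log|F|_B$. On the grid squares themselves, $\log|F|_B-\log|F|$ is bounded independently of $F$.

(ii) The values of $t$ for which $B$ is bad for $F-it$ lie in an interval of length $3\omega(B)$. Also $|v-t|+\eta\asymp|v|+\eta$. Lemma 4.1 therefore gives

$$\mathbb P(B\text{ is bad})\lesssim I_\eta(7B).$$

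In a grid square $Q$, the expected number of bad subsquares of generation $j$ is thus $\lesssim\min(4^j,I_\eta(30Q))$. Each of them is met with probability $\lesssim2^{-j}d/(s'-s)$. Summing over $j$, we find that $Q$ contributes

$$\lesssim\frac{d}{s'-s}\big(1+I_\eta(30Q)^{1/2}\big).$$

Sum over the $O(s(s'-s)/d^2)$ grid squares and use the Cauchy–Schwarz inequality. □

THEOREM 4.1. *A pair which is constant on a nondegenerate continuum is constant.*

PROOF. Suppose that $F\not\equiv0$ vanishes on such a continuum. Then there is a point $x$ which lies on a nondegenerate continuum of zeros and near which $u\not\equiv0$. If the zero set has interior, we find $x$ on the boundary of a maximal disk in that interior. Center the squares $Q_s$ at $x$, fix a small $s_0$, and put $M=\log(1/\eta)$, where $\eta\downarrow0$.

We first bound $I(s)=I_\eta(Q_s)$ from above. Let $s_0\le s<s'\le2s_0$ and $\eta'\ge\eta$. Apply (3.4) and Lemma 4.2 on the inner half of the frame, with $d=(s'-s)/100$ and $|t|<2\eta'$. This gives

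$$\mu(Q_s\cap\{|v|\le\eta'\})\le C\eta'(s'-s)^{-1}(1+I(s')^{1/2}).$$

Summing over $O(M)$ dyadic values of $\eta'$, we obtain

$$I(s)\le CM(s'-s)^{-1}(1+I(s')^{1/2})\le\tfrac12I(s')+C'M^2(s'-s)^{-2}.$$

Since $I(2s_0)<\infty$, iteration along radii whose gaps are proportional to $(3/4)^j$ yields

$$(4.3)\qquad I_\eta(Q_{s_0})\le C''M^2,$$

with $C''$ independent of $\eta$.

Now fix a small $s$. For $s<\rho<2s$, the curve $\partial Q_\rho$ contains a zero of $F$. It also contains a point where $|u|\ge\sup_{Q_s}|u|>0$. So for $|t|<\eta$, the oscillation of $\log|F-it|$ on it is at least $M-O(1)$. Lemma 4.2 with $d=s/100$ gives

$$\liminf_{\eta\to0}M^{-2}I_\eta(Q_{3s}\setminus Q_{s/2})\gtrsim1,$$

with a constant independent of $s$. Summing over many disjoint frames contradicts (4.3). □

By Theorem 4.1 and Lemma 3.3(ii), a nonconstant pair takes each value at isolated points, each with positive index. So it is an open discrete map, and by Stoïlow's theorem it is a local homeomorphism off a discrete set. Since $\mu$ has no atoms, Lemma 3.3(ii) now says that

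$$(4.4)\qquad \mu\ \text{is the pull-back under } F \text{ of length on } i\mathbb R .$$

When $E=\mathbb C$, a pair defined on all of $\mathbb C$ is called *entire*.

LEMMA 4.3. *Let $E=\mathbb C$ and let $W$ be a bounded Jordan domain. Every pair defined near $\overline W$ is a locally uniform limit in $W$ of entire pairs.*

PROOF. By (3.3) and exhaustion, it suffices to approximate a function $h$ harmonic near $\overline W$ by functions harmonic in a given large disk $B_0\supset\overline W$. Let $\nu$ be a signed measure with compact support in $W$ which annihilates the latter functions.

The functional $\varphi\mapsto\int H_W\varphi\,d\nu$ is continuous on the extended Dirichlet space of the part on $2B_0$, by transience and (2.1). Write it as $\mathcal E(w,\varphi)$.

It vanishes if $\varphi$ is harmonic in $B_0$, so $w=0$ outside $B_0$. It vanishes if $\varphi=0$ on $\overline W$, so $w$ is harmonic in $2B_0\setminus\overline W$. By Theorem 4.1, $w=0$ outside $\overline W$. Hence $\int h\,d\nu=\mathcal E(w,h)=0$, and the Hahn–Banach theorem applies. □

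**5. Gluing a smooth medium to a Harnack diffusion.** Let

$$\Omega=\Omega_\ell=\{z:\operatorname{dist}(z,[-\ell,\ell])<1\},\qquad\ell\ge0,$$

so that $\Omega_0=D$. Suppose that $\overline\Omega\subset E$, and put $d(z)=\operatorname{dist}(z,\partial\Omega)$.

A smooth function $\sigma>0$ on $\mathbb C\setminus\partial\Omega$ is *matched* to $X$ if $\sigma=1$ where $d\ge\frac12$, and $\sigma(z)$ is comparable with $c(B(z,d(z)))$ near $\partial\Omega$. By Lemma 2.1 and a partition of unity, such a function exists with comparison constants depending only on $C_H$. In this section $\lesssim$ may also depend on the comparison constants.

We use Whitney extensions, as is usual in trace theory (compare [7]). Cover a thin two-sided collar of $\partial\Omega$, with $\partial\Omega$ removed, by Whitney disks $B_i$. Their centers are $x_i$, and their radii are a small absolute multiple of $d(x_i)$. Let $\psi_i$ be as in (2.3) and let $\varphi_i$ be a smooth partition of unity.

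If $f_i$ is the Lebesgue mean over $B_i$ of $f\in H^1_{\rm loc}$, the Poincaré inequality gives

$$(5.1)\qquad \Gamma\Big(\sum f_i\psi_i\Big)(B_j)\lesssim\int_{20B_j}\sigma|\nabla f|^2 .$$

If $f\in\mathcal F_{\rm loc}$ is monotone, (2.4) gives

$$(5.2)\qquad \int_{B_j}\sigma\Big|\nabla\sum f(x_i)\varphi_i\Big|^2\lesssim\Gamma(f)(20B_j).$$

Both operations preserve continuous boundary values.

LEMMA 5.1. (i) *A function in $C(\partial\Omega)$ has a continuous extension with finite $\Gamma$-energy in $\Omega$ if and only if it has one with finite $\sigma$-energy outside $\overline\Omega$. It is then the restriction of a function in $\mathcal F\cap C_c(E)$.*

(ii) *Let $g$ be continuous near $\overline\Omega$. Suppose that, off $\partial\Omega$, it belongs to $\mathcal F_{\rm loc}$ and has finite energy. Then $g\in\mathcal F_{\rm loc}$ across $\partial\Omega$, and $\Gamma(g)(\partial\Omega)=0$.*

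PROOF. If an interior extension has finite energy, so does the harmonic extension, by the Dirichlet principle on an exhaustion of $\Omega$. The harmonic extension is monotone. Reflection in $\partial\Omega$ is bi-Lipschitz on the collar and changes $\sigma$ by a bounded factor. So (5.1) and (5.2), with cutoffs away from $\partial\Omega$, prove the equivalence in (i).

Take a reflection-invariant extension $f$ of finite $\sigma$-energy on the collar, and put $\tilde g=\sum f_i\psi_i$. Form $g_n$ in the same way, except that the Whitney disks in $\{d<2^{-n}\}$ are replaced by a cover of this strip by disks of the last retained size. Each new disk receives the value $f_i$ of a nearest retained disk.

Then $g_n\in\mathcal F_{\rm loc}$ across $\partial\Omega$, and $g_n\to\tilde g$ uniformly. By (2.3) and the Poincaré inequality,

$$\Gamma(g_n)(\{d<2^{1-n}\})\lesssim\int_{\{d<C2^{-n}\}}\sigma|\nabla f|^2\longrightarrow0 .$$

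So $g_n$ converges in energy. Hence $\tilde g\in\mathcal F_{\rm loc}$ and $\Gamma(\tilde g)(\partial\Omega)=0$. This completes (i).

For (ii), take $\tilde g$ with the boundary values of $g$, and put $w=g-\tilde g$. The functions $\operatorname{sgn}(w)(|w|-\varepsilon)^+$ vanish near $\partial\Omega$ and converge to $w$ uniformly and in energy. □

Let $\mathcal C$ consist of the functions $f\in C_c(\mathbb C)$ which belong to $\mathcal F_{\rm loc}$ in $\Omega$ and to $H^1_{\rm loc}$ outside $\overline\Omega$, and for which

$$\mathcal E'(f,f)=\Gamma(f)(\Omega)+\int_{\mathbb C\setminus\overline\Omega}\sigma|\nabla f|^2<\infty .$$

Let $m'$ be $m$ on $\Omega$ and Lebesgue measure elsewhere. Both terms are lower semicontinuous in $L^2(m')$, so the form is closable. It is Markovian and strongly local.

THEOREM 5.1. *The closure of $(\mathcal E',\mathcal C)$ is the Dirichlet form of a Harnack diffusion on $\mathbb C$. Its Harnack constant depends only on $C_H$ and the comparison constants of $\sigma$, and not on $\ell$.*

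PROOF. Write $\Gamma'$ for the new energy measures. Away from $\partial\Omega$, the Harnack inequality is that of $X$ or follows from Moser's theorem. So let $B$ be a small disk of radius $r$ within distance $100r$ of $\partial\Omega$. We prove the analogues of the cutoff estimate and of Lemma 2.3, and then apply the classical planar argument to $\log h$.

Let $e$ be the equilibrium potential of $\overline B$ in $2B$. Keep $e$ on $\overline\Omega$ and replace it by $\sum e(x_i)\varphi_i$ outside. By (5.2), we obtain a function in $\mathcal C$ with energy $\lesssim c(B)$, equal to $1$ on $B/2$ and supported in $3B$. In particular the form is regular.

Next let $A_0,A_1\subset B$ be as in Lemma 2.3 with $\theta=1/100$. Let $f\in\mathcal C$, with $f=j$ on $A_j$. For an exterior Whitney disk, put $a_i=j$ if $2B_i$ meets $A_j$, and $a_i=f_i$ otherwise. The Euclidean Poincaré inequality for functions vanishing on a continuum gives

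$$c(B_i)|a_i-f_i|^2\lesssim\int_{4B_i}\sigma|\nabla f|^2.$$

Let $g=f$ on $\overline\Omega$ and $g=\sum a_i\psi_i$ outside. Then $g=j$ on $A_j$. By Lemmas 5.1(ii) and 2.3,

$$(5.3)\qquad c(B)\lesssim\Gamma(g)(2B)\lesssim\Gamma'(f)(3B).$$

Now let $h$ be bounded, bounded away from zero, and $\mathcal E'$-harmonic in $12B$. Take $h_n\in\mathcal C$ converging to $h$ in $L^2$ and in energy on $10B$. Let $t<\operatorname{ess\,sup}_Bh$.

We claim that, for large $n$, the set $\{h_n>t\}$ contains a path from $B$ to $\partial(2B)$. If not, let $O_n\subset2B$ be the union of its components which meet $B$, and put $\phi_n=(h_n-t)1_{O_n}\in\mathcal C$. Then

$$\mathcal E'(\phi_n,\phi_n)=\mathcal E'(h_n-h,\phi_n),$$

so the energy of $\phi_n$ tends to zero. A weak limit of $\phi_n$ is constant on each side of $\partial\Omega$ and vanishes outside $2B$. It is therefore zero. But it equals $(h-t)^+$ on $B$, a contradiction.

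The same holds for $\{h_n<s\}$ when $s>\operatorname{ess\,inf}_Bh$. If $s<t$, apply (5.3) on $2B$ to a truncation of $\log h_n$, and let $n\to\infty$. This gives

$$c(B)\log^2(t/s)\lesssim\Gamma'(\log h)(6B).$$

Let $\chi$ be a cutoff function for $6B$ in $10B$. Testing the equation with $\chi^2/h$ bounds the right-hand side by $4\mathcal E'(\chi,\chi)\lesssim c(B)$. So $t/s\lesssim1$, and (2.1) follows by chaining. □

We call this process the *glued diffusion*. Its pairs in $\Omega$ are those of $X$.

**6. Exponential solutions with prescribed zeros.** In this section $X$ is a Harnack diffusion on $\mathbb C$ whose form is $\int|\nabla f|^2$ on $\{|z|>2\}$. Its pairs are holomorphic there.

LEMMA 6.1. *For each $k\in\mathbb C$ and each polynomial $P$, there is a unique entire pair*

$$F[P]=e^{kz}(P(z)+O(1/z)),\qquad z\to\infty .$$

*It depends smoothly on $k$. If $P\ne0$, it has $\deg P$ zeros, counted with their indices. For $k=0$, these pairs approximate every entire pair uniformly on $\{|z|\le2\}$.*

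PROOF. The winding number on a large circle counts the zeros, by Lemma 3.3. For $P=0$ it would be negative unless $F\equiv0$. This proves uniqueness.

Let $\mathcal A$ be the Banach space of holomorphic functions on $\{|z|<3\}$ which are $\frac12$-Hölder. For $g\in\mathcal A$, solve the Dirichlet problem for $X$ in this disk with data $\operatorname{Re}g$. On $2<|z|<3$, split the resulting pair as $F=F_++F_-$, into nonnegative and negative powers. Fix the imaginary constant by $\operatorname{Im}F_+(0)=\operatorname{Im}g(0)$.

Since $F_-$ is holomorphic in $|z|>2$ and $\operatorname{Re}(F_+-g)=-\operatorname{Re}F_-$ on $|z|=3$, the real-linear operator

$$T_kg=e^{kz}(e^{-kz}F)_+=F_++e^{kz}(e^{-kz}F_-)_+$$

is the identity plus a compact operator on $\mathcal A$. It depends smoothly on $k$. The equation $T_kg=e^{kz}P$ says exactly that $F$ extends to a pair $F[P]$. By uniqueness $T_k$ is injective, so it is invertible.

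Finally, if $F$ is entire, then $F_+$ is an entire function. Apply $T_0^{-1}$ to its Taylor polynomials. □

For $k\ne0$ and $|b|=1$, put

$$\varphi_{b,k}=k^{-1}\log(F[b]/b)=z+O(1/z).$$

This map has degree one and positive local indices, so it is a homeomorphism of $\mathbb C$. It is conformal in $|z|>2$. By Koebe's theorem,

$$(6.1)\qquad |\varphi_{b,k}(z)|\le2\max(|z|,2).$$

Let $S\subset\mathbb C$ consist of $n$ points. By the count of zeros and of dimensions, evaluation on $S$ is an isomorphism from $\{F[P]:\deg P<n\}$ onto $\mathbb C^n$. So there is a unique entire pair

$$F_S[P]=e^{kz}z^n(P(z)+O(1/z))$$

which vanishes on $S$. Put $\Pi_S(k)=\{F_S[b]:b\in\mathbb C\}$. The nonzero elements of this real plane have simple zeros on $S$ and no others. Define $a_S(k)$ and $\tau_S(k)$ by

$$F_S[b]=e^{kz}z^n\Big(b+\frac{a_Sb+\overline{\tau_Sb}}{z}+\cdots\Big).$$

Let $\Lambda$ be a real-valued linear functional on entire pairs, bounded by a multiple of the supremum over some compact set. Its *transform* $A_S(k)$ is defined by

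$$\Lambda F_S[b]=\operatorname{Re}(bA_S(k)).$$

From now on, $\partial$ and $\bar\partial$ refer to $k$ unless we say otherwise.

LEMMA 6.2. *We have*

$$(6.2)\qquad \bar\partial A_S=\tau_S\overline{A_S},\qquad\bar\partial a_S=|\tau_S|^2,\qquad|\tau_S|\le2 .$$

*If $S'=S\cup\{\lambda\}$ with $\lambda\notin S$, then*

$$(6.3)\qquad A_{S'}=\partial A_S-(a_S-a_{S'})A_S+\tau_{S'}\overline{A_S}.$$

*If $\Lambda$ annihilates $\{F_S[P]:\deg P\le1\}$ at $k_0$, then $A_S$ and its gradient vanish at $k_0$.*

PROOF. The derivative of $F_S[b]$ with respect to $k$, in a direction $h\in\mathbb C$, is a pair vanishing on $S$. Its expansion identifies it as

$$(6.4)\qquad F_S\big[hbz+h(a_Sb+\overline{\tau_Sb})\big].$$

Write $\Lambda F_S[bz]=\operatorname{Re}(bA^1)$. Applying $\Lambda$ to (6.4) gives $\partial A_S=A^1+a_SA_S$ and $\bar\partial A_S=\tau_S\overline{A_S}$. The last assertion of the lemma follows.

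Compare the coefficients of $e^{kz}z^{n-1}$ in the derivative and in (6.4), and keep the terms proportional to $\bar hb$. This gives $\bar\partial a_S=|\tau_S|^2$. The identity $F_{S'}[b]=F_S[bz+a_{S'}b+\overline{\tau_{S'}b}]$ gives (6.3).

Finally, $F_S[i]/F_S[1]=i(1-2\bar\tau_S/z+\cdots)$ is holomorphic in $|z|>2$. It is never real off $S$, since $F_S[i-s]$ has no further zero for real $s$. So it has positive imaginary part, and Carathéodory's inequality gives $|\tau_S|\le2$. □

LEMMA 6.3. *For fixed $S$ with $n$ points,*

$$(6.5)\qquad |A_S(k)|\le C_S(1+|k|)^n\sup_{|k'-k|\le3n}|A_\varnothing(k')| .$$

*For fixed $\chi\in C_c^\infty(\mathbb C)$, as $R\to\infty$,*

$$(6.6)\qquad \int\chi(k/R)\big(|\tau_S|^2-|\tau_\varnothing|^2\big)\,d^2k=O(R).$$

PROOF. We pass inductively from $S$ to $S'=S\cup\{\lambda\}$. Put $\beta=a_S-a_{S'}$, and let $\tilde A$ be the transform of $F\mapsto\operatorname{Re}F(\lambda)$.

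The function $\tilde A_S$ has no zero. By (6.1) and (6.5), $\log|\tilde A_S|\le C(1+|k|)$, and by (6.2), $|\bar\partial\log\tilde A_S|\le2$. Subtract a Cauchy transform on $|k|<2R$ and apply the Borel–Carathéodory inequality. It follows that $\log\tilde A_S=O(1+|k|)$. Since $\tilde A_{S'}=0$, (6.3) shows that

$$\beta=\partial\log\tilde A_S+O(1).$$

Interior estimates for $\bar\partial$ now give $\|\beta\|_{L^4(B(k,2))}=O(1+|k|)$. For any $\Lambda$, the same estimates, (6.2) and (6.3) give

$$|A_{S'}(k)|\le C\|A_{S'}\|_{L^4(B(k,2))}\le C'(1+|k|)\sup_{B(k,3)}|A_S| .$$

This proves (6.5). Since $|\tau_S|^2-|\tau_{S'}|^2=\bar\partial\beta$, integration by parts and the formula for $\beta$ prove (6.6). □

LEMMA 6.4. *Let $\delta>0$. Suppose that $X$ is a glued diffusion for $\Omega_\ell$, rescaled by $z\mapsto z/\ell$. If $\ell$ is large enough in terms of $\delta$ and the Harnack constant, then*

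$$(6.7)\qquad \limsup_{k\to\infty}\ \sup_{|b|=1,\ |z|\le3}|\varphi_{b,k}(z)-z|\le\delta .$$

*Moreover, with an absolute constant $C_0$, for every $S$,*

$$(6.8)\qquad \limsup_{R\to\infty}R^{-2}\int_{|k|<R}|\tau_S|^2\,d^2k\le C_0\delta .$$

PROOF. Let $F=F[b]$. By (4.4), $d\mu/|v|$ is the pull-back under $\log F$ of length on the lines $\operatorname{Im}w\in\frac\pi2+\pi\mathbb Z$. Since $\log F$ is injective, (6.1) gives

$$I_0(B(0,4))\le C|k|^2,\qquad|k|\ge1 .$$

Given $|z|\le3$ and an integer $J$, consider the frames about $z$ with $s=8^{-j}$ and $s'=2s$, for $1\le j\le J$. For small $d$ their $30d$-neighborhoods are disjoint. So one of them has $I_0\le C|k|^2/J$. Apply Lemma 4.2 with $\eta\to0$. We obtain a square about $z$ on whose boundary $\log F$ has oscillation $\lesssim|k|J^{-1/2}+O(1)$. As $\varphi_{b,k}$ is a homeomorphism,

$$\operatorname{osc}_{B(z,8^{-J})}\varphi_{b,k}\lesssim J^{-1/2}+o(1),\qquad k\to\infty,$$

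uniformly in $z$ and $b$. Thus every sequence $\varphi_{b,k}$ with $k\to\infty$ has a uniformly convergent subsequence. The limits have a common modulus of continuity, which depends only on the Harnack constant.

Off $\ell^{-1}\overline\Omega_\ell$, the function $\tilde F=\sigma^{1/2}u+i\sigma^{-1/2}v$ satisfies $|\partial_{\bar z}\tilde F|\le C|\tilde F|$ and $\log\tilde F=\log F+O(1)$. These bounds are locally uniform and independent of $k$. So the limits are holomorphic there.

Now let $\ell\to\infty$ through any sequence of such diffusions with a common Harnack constant. Any limit of these limits is continuous on $\mathbb C$, holomorphic off $[-1,1]$, and equal to $z+O(1/z)$ at infinity. By Morera's theorem it is $z$. This proves (6.7).

The coefficient of $1/z$ in $k\varphi_{1,k}$ is $a_\varnothing+\bar\tau_\varnothing$. Hence $\limsup_{k\to\infty}|a_\varnothing(k)|/|k|\le3\delta$. Stokes' theorem and (6.2) give (6.8) for $S=\varnothing$. The general case follows from (6.6). □

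**7. Characterization of point evaluations.** We prepare one lemma.

LEMMA 7.1. *For each $\varepsilon>0$ there is $\delta>0$ with the following property. Let $A$ be a solution of $\bar\partial A=\tau\bar A$ without zeros, where $|\tau|\le2$ and $\tau$ satisfies (6.8). Suppose that $\log|A(k)|\le3|k|$ for large $k$. Then for every sufficiently large $R$ there is $\zeta$, with $|\zeta|\le3$, such that*

$$|\log A(k)-\zeta k|\le\varepsilon R,\qquad|k|\le R .$$

PROOF. The functions $R^{-1}\log A(Rk)$ have bounded $\bar\partial$-derivative, their real parts are locally bounded above, and their values at $0$ tend to $0$. Subtracting Cauchy transforms shows that they are precompact under locally uniform convergence. Each limit $g$ as $R\to\infty$ satisfies

$$g(0)=0,\qquad\operatorname{Re}g\le3|k|,\qquad|\bar\partial g|\le2,\qquad\int_{|k|<\rho}|\bar\partial g|^2\le C_0\delta\rho^2\quad(\rho>0).$$

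These conditions define compact sets. As $\delta\downarrow0$, the sets decrease to $\{k\mapsto\zeta k:|\zeta|\le3\}$. □

We call $\zeta$ a *slope* of $A$ at radius $R$.

THEOREM 7.1. *Let $X$ be a Harnack diffusion on $\mathbb C$, and let $L$ be a real-linear map from its entire pairs to $\mathbb C$. Suppose that there is a compact set $K$ such that*

$$(7.1)\qquad LF\in F(K)\qquad\text{for every entire pair }F.$$

*Then there is $x\in K$ such that $LF=F(x)$ for all $F$.*

PROOF. Call a compact set satisfying (7.1) a *carrier*. The intersection of a chain of carriers is a carrier, so we may assume that $K$ is minimal. Suppose that it has more than one point.

*Step 1: reduction to a thin neck.* Let $q_0,q_1\in K$ realize the diameter of $K$. Prolong the segment $[q_0,q_1]$ slightly to $[q'_0,q'_1]$. The rest of the line through these points misses $K$. The function

$$\log\frac{z-q_0'}{q_1'-z}$$

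maps the plane slit along these two rays onto a strip of half-width $\pi$. Divide it by a number slightly less than $\pi$ and translate it. In the new coordinate, the strip contains $\overline\Omega_\ell$, the set $K$ lies in $[-\ell,\ell]\times(-1,1)$, and $K$ meets both lines $\operatorname{Re}z=\pm\ell$. As $q_j'\to q_j$, we have $\ell\to\infty$.

Glue a matched medium outside $\Omega_\ell$ and rescale by $1/\ell$. By Theorem 5.1, the Harnack constant is bounded independently of $\ell$. Put $\varepsilon=1/40$ and take $\delta\le\varepsilon/2$ from Lemma 7.1. Fix $\ell\ge2$ so large that Lemma 6.4 applies.

By Lemma 4.3, the entire pairs of the old and the new diffusion have the same closure in $C(K)$. Since $|LF|\le\sup_K|F|$, the map $L$ extends to this closure. A compact subset of $K$ is a carrier for one class of pairs if and only if it is a carrier for the other. We may thus work with the new diffusion, for which $K$ is a minimal carrier meeting $\operatorname{Re}z=-1$ and $\operatorname{Re}z=1$.

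*Step 2: prescribing zeros does not move the slopes.* Call a finite set $S$ *regular* if $L$ is injective on $\Pi_S(k)$ for every $k$. By (7.1), every $S$ disjoint from $K$ is regular. Let $A^c_S$ be the transform of $\operatorname{Re}(cL)$, where $|c|=1$. If $S$ is regular, then $A^c_S$ has no zeros. Lemma 7.1 applies to it, by (6.5) and Lemma 6.4.

Let $\zeta=\zeta(R)$ be a slope of $A^1_\varnothing$. The ratio $A^i_\varnothing/A^1_\varnothing$ is never real, so its argument is bounded. Hence a slope of $A^i_\varnothing$ differs from $\zeta$ by at most $2\varepsilon+o(1)$. Taking real combinations, we get

$$\log|A^c_\varnothing(k)|\le\operatorname{Re}(\zeta k)+4\varepsilon R,\qquad|k|\le R,$$

for large $R$. By (6.5), the same bound holds for $A^c_S$ on $|k|\le R-3|S|$, with $5\varepsilon$ in place of $4\varepsilon$. If $S$ is regular, a slope of $A_S^c$ must therefore lie within $7\varepsilon$ of $\zeta$. Thus, for large $R$,

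$$(7.2)\qquad |\log A^c_S(k)-\zeta k|\le8\varepsilon R,\qquad|k|\le R .$$

Only the threshold for $R$ depends on $S$. The error does not grow with the number of zeros.

Similarly, let $\lambda\in K\setminus S$, and let $\tilde A$ be the transform of $F\mapsto\operatorname{Re}(c'F(\lambda))$, where $c'\ne0$. By (6.7), $\log|\tilde A_\varnothing(k)|\le\operatorname{Re}(\lambda k)+\varepsilon|k|$ for large $k$. The same argument gives

$$(7.3)\qquad |\log\tilde A_S(k)-\lambda k|\le8\varepsilon R,\qquad|k|\le R .$$

Choose $R_j\to\infty$ along which $\operatorname{Re}\zeta(R_j)$ has one sign. By symmetry, suppose that $\operatorname{Re}\zeta(R_j)\ge0$. Put

$$K_1=K\cap\{\operatorname{Re}z\ge-\tfrac12\}\subsetneq K .$$

*Step 3: every finite set disjoint from $K_1$ is regular.* Start with the points outside $K$ and add the others one at a time. So let $S$ be regular, let $\lambda\in K\setminus(K_1\cup S)$, and suppose that $S\cup\{\lambda\}$ fails to be regular at $k_0$.

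Then $F\mapsto(LF,F(\lambda))\in\mathbb C^2$ has a kernel in the four-dimensional real space $\{F_S[P]:\deg P\le1\}$. So some nontrivial combination $\operatorname{Re}(cLF+c'F(\lambda))$ annihilates this space. Both $L$ and evaluation at $\lambda$ map $\Pi_S(k_0)$ onto $\mathbb C$. Hence $c$ and $c'$ are both nonzero, and we may take $|c|=1$. By Lemma 6.2, the transform

$$A=A^c_S+\tilde A_S=\tilde A_S\,(e^{\Delta}+1),\qquad\Delta=\log A^c_S-\log\tilde A_S,$$

vanishes at $k_0$ together with its gradient. Put $w=\Delta(k_0)$.

We have $|\zeta(R_j)-\lambda|>\frac12>16\varepsilon$. So by (7.2) and (7.3), $\Delta-w$ has winding number $1$ on $|k|=R_j$ for large $j$. In particular $A\not\equiv0$.

By the similarity principle [5], a solution of $\bar\partial A=\tau\bar A$ is locally a holomorphic function times a continuous function without zeros. So all zeros of $\Delta-w$ are isolated and have positive index, and the zero at $k_0$ has index at least $2$. This contradicts the winding number.

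*Step 4: $K_1$ is a carrier.* Otherwise, since $L$ fixes the constants, there is an entire pair with $LF=0$ and no zero on $K_1$. We show that such a pair can be chosen with polynomial growth and only simple zeros.

Put $k=0$ and $\mathcal P_n=\{F[P]:\deg P\le n\}$. For large $n$, the restriction of $L$ to $\mathcal P_n$ is not a point evaluation. Otherwise the point would be independent of $n$ and would lie in $K$, because $F[z]$ is injective. By density it would be a carrier, contrary to minimality.

By Lemma 6.1, for large $n$ there are elements of $\mathcal P_n\cap\ker L$ of exact degree $n$ with no zero on $K_1$. They form a relatively open set. Choose $F$ in this set with the largest number of distinct zeros.

Let $x$ be a zero of $F$. There is $G\in\mathcal P_n\cap\ker L$ with $G(x)\ne0$. For small real $s$, the pair $F+sG$ has a zero near each zero of $F$. By maximality it has exactly one zero $x(s)$ near $x$. The map $s\mapsto x(s)$ is continuous and injective. So, near $x$, the set where $F/G$ is real is a single arc.

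By the Schoenflies theorem, there is a small Jordan curve around $x$ which meets this arc exactly twice. The winding number of $F/G$ on this curve is at most $1$. Hence $x$ is a simple zero.

Thus $F\in\Pi_S(0)$, where $S$ is its zero set. Since $S$ misses $K_1$ and $LF=0$, this contradicts Step 3. So $K_1$ is a carrier, which contradicts the minimality of $K$. □

**8. Determination of the absorbed process by the Feller measure.** We are now ready for the main result.

THEOREM 8.1. *Let $X^1$ and $X^2$ be Harnack diffusions on domains containing $\overline D$, with Feller measures $U^1$ and $U^2$ on $\partial D$. The following are equivalent.*

(i) *$U^1=U^2$ off the diagonal.*

(ii) *There is a homeomorphism $\Phi$ of $\overline D$, equal to the identity on $\partial D$, such that $f\mapsto f\circ\Phi$ maps $\mathcal F^1\cap C_c(D)$ onto $\mathcal F^2\cap C_c(D)$ and*

$$(8.1)\qquad \mathcal E^2(f\circ\Phi,f\circ\Phi)=\mathcal E^1(f,f).$$

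*In this case $\Phi(X^2_D)$ is a time change of $X^1_D$.*

PROOF. Assume (ii). Then $\Phi$ preserves harmonic functions and energy measures in $D$. So the boundary classes of Lemma 5.1(i) agree, and by (1.1) so do the two Douglas integrals on this class. Polarizing on functions with disjoint supports gives (i).

Now assume (i). We first show that the two diffusions accept the same exterior. Let $B,B'$ be small disks of radius $r$, with centers on $\partial D$ at distance $10r$. For either diffusion, let $g,f$ be their respective equilibrium potentials in $2B,2B'$. By (1.1),

$$U(f\otimes g)=-\mathcal E(Hf,g).$$

This is $\lesssim c(B)$ by the Cauchy–Schwarz inequality. The function $Hf$ is subharmonic in $2B$, vanishes on $2B\setminus D$, and is $\gtrsim1$ at a point of $B/2$. So Lemma 2.2 gives the reverse bound. Therefore

$$c^1(B)\lesssim U(2B'\times2B)\lesssim c^2(2B)\lesssim c^2(B),$$

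and likewise with the indices exchanged. One function $\sigma$ is thus matched to both diffusions. Let $Y^1,Y^2$ be the glued diffusions.

By Lemma 5.1(i), their cores have the same restrictions to $\mathbb C\setminus D$. By (1.1), $\Gamma^j(H^jf,H^jg)(D)$ does not depend on $j$ for such restrictions. Consequently, if $u_1$ is $Y^1$-harmonic on $\mathbb C$, then the function $u_2$, equal to $u_1$ outside $D$ and to $H^2u_1$ in $D$, is $Y^2$-harmonic on $\mathbb C$. The conjugates can be chosen to agree outside $D$. We obtain a linear bijection $F_1\mapsto F_2$ between the entire pairs of $Y^1$ and $Y^2$, with $F_1=F_2$ on $\mathbb C\setminus D$.

Let $p\in D$. If $F_2(p)\notin F_1(\partial D)$, then

$$\deg(F_1,D,F_2(p))=\deg(F_2,D,F_2(p))\ge1.$$

So in every case $F_2(p)\in F_1(\overline D)$. Theorem 7.1 gives a point $\Phi(p)\in\overline D$ such that

$$(8.2)\qquad F_2(p)=F_1(\Phi(p))\qquad\text{for all }F_1 .$$

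Put $\Phi(p)=p$ outside $D$. If $F_1=F[z]$ with $k=0$, then $F_1$ and $F_2$ are both homeomorphisms of $\mathbb C$. So $\Phi=F_1^{-1}\circ F_2$ is a homeomorphism.

By (8.2) and Lemma 4.3, composition with $\Phi$ takes local pairs of $Y^1$ to local pairs of $Y^2$. By (4.4), it preserves the measures $\mu_{u-s}$. For harmonic $u$ we have $\Gamma(u)=\int\mu_{u-s}\,ds$, since both sides are the Riesz measure of $u^2/2$. Hence

$$(8.3)\qquad \Phi_*\Gamma^2(u\circ\Phi)=\Gamma^1(u)\qquad\text{wherever $u$ is harmonic.}$$

Let $0\le f\in\mathcal F^1\cap C_c(D)$. Fix $n\ge1$ and $0<\varepsilon<\frac12$. For $j\ge0$, choose a compact set $A_j$ and an open set $O_j$, both made of finitely many grid squares, such that

$$\{nf\ge j+1\}\subset A_j\subset\{nf\ge j+1-\varepsilon\},\qquad\{nf\ge j+\varepsilon\}\subset O_j\subset\{nf>j\}.$$

Let $e_j$ be the $X^1$-equilibrium potential of $A_j$ in $O_j$. It is continuous. It is harmonic on $\{0<e_j<1\}$, and this set carries its energy. By (8.3) and truncation, $e_j\circ\Phi$ belongs to $\mathcal F^2$ and has the same energy as $e_j$.

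The function $f_n=n^{-1}\sum_je_j$ is within $1/n$ of $f$, and the sets $\{0<e_j<1\}$ are disjoint. Comparing $e_j$ with a truncation of $f$, we get

$$\mathcal E^2(f_n\circ\Phi,f_n\circ\Phi)=n^{-2}\sum_j\mathcal E^1(e_j,e_j)\le(1-2\varepsilon)^{-2}\mathcal E^1(f,f).$$

Let $n\to\infty$ and $\varepsilon\to0$. Then $f\circ\Phi\in\mathcal F^2$, with energy at most that of $f$. Splitting a general $f$ into its positive and negative parts, and exchanging the two diffusions, proves (8.1).

Finally, capacities and extended Dirichlet spaces are determined by these cores. So $\Phi(X^2_D)$ and $X^1_D$ have the same extended Dirichlet space, and $\Phi_*m^2$ is a smooth measure with full quasisupport for $X^1_D$. By [11], Theorem 6.2.1, the time change of $X_D^1$ by this measure has the Dirichlet form of $\Phi(X^2_D)$. □

Taking $X^1$ to be Brownian motion, we obtain the converse of the original formula of Douglas.

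COROLLARY 8.1. *Let $X$ be a Harnack diffusion near $\overline D$. Its Feller measure is*

$$U(d\xi,d\eta)=\frac{d\xi\,d\eta}{4\pi(1-\cos(\xi-\eta))}$$

*off the diagonal if and only if a homeomorphism of $\overline D$ fixing $\partial D$ takes $X_D$ to a time change of absorbing Brownian motion.*
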